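\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm, mathrsfs}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}

\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Bb}{\breve{B}}
\newcommand{\dDen}{\partial\mathrm{Den}}
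\DeclareMathOperator{\Den}{Den}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Local densities and special cycles in residue characteristic 2]
{Local densities of ramified hermitian lattices and the Kudla--Rapoport formula in residue characteristic 2}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G18, 11E39, 14L05; Secondary 11E95, 14G35}

\begin{abstract}
Let $E/F$ be a ramified quadratic extension of $p$-adic fields. For odd $p$, Li and Liu proved that derivatives of local densities of hermitian lattices are intersection numbers of special divisors on the exotic smooth Rapoport--Zink space. We construct such a space for every $p$, using quadratic forms on displays in place of polarizations, and prove the same identity on it. There is no restriction on the rank, on $F$, or on the different of $E/F$. In particular, the local arithmetic Siegel--Weil formula holds for every wildly ramified quadratic extension of a $2$-adic field.
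\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{in}

Local densities of hermitian lattices have two main uses. Their values are the Euler factors of the mass formula and, more generally, of the Siegel--Weil formula. Their derivatives are expected to be arithmetic intersection numbers on unitary Shimura varieties. In both cases the hardest place is a ramified quadratic extension $E/F$ of residue characteristic $2$.

For the values, Gan and Yu \cite{GY} introduced the method of smooth integral models. Cho \cite{C2, C3} carried it out for ramified hermitian lattices when $F/\mathbb{Q}_2$ is unramified. For quadratic lattices, all dyadic fields have now been treated by Cho, Lee and Lee \cite{CLL}.

For the derivatives, the basic local statement is the conjecture of Kudla and Rapoport \cite{KR}. Li and Zhang \cite{LZ} proved it in its original form, with $E/F$ unramified. When $E/F$ is ramified, there is a formally smooth Rapoport--Zink space, the exotic smooth model of \cite{RSZ17, RSZ18}. On it the formula was proved by Li and Liu \cite{LL} in even rank and by Yao \cite{Yao} in odd rank. He, Li, Shi and Yang \cite{HLSY} treated the semistable Kr\"amer model. All of these works assume that $p$ is odd, so none of them applies to the prime $2$ of $\mathbb{Q}(i)$. For ramified $E/F$ with $p=2$, Kirch \cite{Ki} constructed a Rapoport--Zink space for $\mathrm{GU}(1,1)$, and J.~Yang \cite{Yang} constructed local models in odd rank. To our knowledge, no Kudla--Rapoport formula in general rank has been formulated or proved in this case.

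In this paper we construct the smooth model and prove the formula for every ramified $E/F$. Let $B$ be the ring of integers of $E$, let $\Bb$ be its completed maximal unramified extension, and let $f$ be the cardinality of the residue field of $B$. Let $\bV$ be the nonsplit hermitian space of even dimension $n\geq 2$. The derivative $\dDen(L)$ of the local density and the type $t(L)$ of a lattice are defined in Section \ref{sec2}.

\begin{Thm}\label{main}
Let $E/F$ be any ramified quadratic extension of $p$-adic fields, for any prime $p$.
\begin{enumerate}
\item The moduli problem $\cN=\cN_n$ of Definition \ref{defN} is represented by a formal scheme which is formally smooth of relative dimension $n-1$ over $\Bb$. Every nonzero $x\in\bV$ defines an effective Cartier divisor $\cZ(x)$ on $\cN$.
\item Let $L\subset\bV$ be a lattice with basis $x_1,\dots,x_n$. Then
\[
\chi\bigl(\cN,\ \cO_{\cZ(x_1)}\otimes^{\mathbb L}\cdots\otimes^{\mathbb L}\cO_{\cZ(x_n)}\bigr)
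=\dDen(L)=2\sum_{\substack{L'\supset L\\ L'\ \mathrm{integral}}}\ \prod_{i=1}^{t(L')/2-1}(1-f^{2i}).
\]
\end{enumerate}
\end{Thm}

The formula in odd rank is Corollary \ref{odd}. For odd $p$ we obtain a new proof of the theorem of Li and Liu. Our results are local: we do not construct global integral models.

We follow the strategy of \cite{LZ, LL}. Both sides are split into horizontal and vertical parts, and the vertical parts are controlled by the support of a Fourier transform, of which only a partial transform is needed, as in \cite{HLSY}. Three steps require new arguments when $p=2$.

First, a polarization records only the bilinear form $\Tr h(x,y)$, whereas the level structure depends on the quadratic form $h(x,x)$. Quadratic refinements were used for local models in \cite{Yang}. We put one on the display of the $p$-divisible group, and show that the resulting functor is representable.

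Second, the vertical part is computed in \cite{LL} from the Bruhat--Tits stratification and the Tate conjecture for Deligne--Lusztig varieties. We use neither. We work on an arbitrary curve in the special fiber and deduce the required identity from Moore's determinant formula (Theorem \ref{fourier}).

Third, the lattice computations in \cite{LL} rest on normal forms which are not available when $p=2$. We replace them by a sign change in Gauss sums (Lemma \ref{cancel}) and by an induction on norm generators of the dual lattice (Proposition \ref{unique}). No case distinction according to the ramification occurs.

Section \ref{sec2} contains the results on lattices. We construct $\cN$ and its special cycles in Section \ref{sec3} and study the special fiber in Section \ref{sec4}. The final formulas are proved in Section \ref{sec5}. The proof of Lemma \ref{cancel} is postponed to Appendix \ref{appA}, and Appendix \ref{appB} gives two examples which show the effect of wild ramification.

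\section{Hermitian lattices and notations}\label{sec2}

\subsection{Notations}
\begin{itemize}
\item $F$ is a finite extension of $\mathbb{Q}_p$, with ring of integers $A$, normalized valuation $\ord$, and residue field $\kappa$ of cardinality $f$. We fix an additive character $\psi$ of $F$ which is trivial on $A$ and on no larger fractional ideal.
\item $E/F$ is a ramified quadratic extension, with ring of integers $B$, conjugation $b\mapsto\bar b$, norm $\Nm$, trace $\Tr$, and quadratic character $\eta$.
\item $\pi$ is a uniformizer of $B$. We put
\[
\varpi=\pi\bar\pi,\qquad \delta=\pi-\bar\pi,\qquad d=\ord \Nm(\delta).
\]
Then $\delta$ generates the different, $\Tr(\pi/\delta)=1$, and $\eta$ has conductor $\varpi^dA$. We have $d=1$ exactly when $p$ is odd. Cases 1 and 2 of \cite{C2,C3} have $d=2$ and $d=3$.
\item Hermitian forms $h$ are linear in the first variable. We put $q(x)=h(x,x)$ and $(x,y)=\Tr h(x,y)$. For any quadratic form $q$, the symbol $(x,y)$ denotes its polar form $q(x+y)-q(x)-q(y)$.
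\item A lattice is a free $B$-module $L$ of finite rank with a nondegenerate hermitian form on $L\otimes_BE$. It is \emph{integral} if $q(L)\subset A$. Its dual is
\[
L^\vee=\{x:(x,L)\subset A\}=\{x:\delta h(x,L)\subset B\}.
\]
\item If $L$ is integral, then $L\subset L^\vee$ and $\delta h$ induces an alternating form on $L/\pi L$. The \emph{type} $t(L)$ is the dimension of its radical. It has the same parity as the rank.
\item $H$ is the lattice $B^2$ with $q(b_1,b_2)=\Tr(b_1\bar b_2/\delta)$. It is integral and self-dual. The lattice of rank one with Gram matrix $(a)$ is denoted by $\langle a\rangle$, and $\ell$ denotes length.
\item $\bV$ is the nonsplit hermitian space of dimension $n=2r\geq2$.
\end{itemize}

\begin{Lem}\label{split}
An integral lattice $L$ is isometric to $H^a\perp L_1$, where $L_1$ has rank $t(L)$ and $L_1\subset\pi L_1^\vee$. In particular, every integral lattice of rank $n$ in $\bV$ has type at least $2$.
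\end{Lem}

\begin{proof}
Suppose that $x,y\in L$ and $\delta h(x,y)=1$. Then $Bx+By$ is self-dual, so it splits off, and it suffices to show that it is isometric to $H$. For $c\in A$ we have $q(x+c\bar\pi y)=q(x)+c+\varpi q(y)c^2$, which has a root by Hensel's lemma. After changing $x$ and rescaling $y$, we may thus assume that $q(x)=0$. Then $y-q(y)\pi x$ is isotropic too.
\end{proof}

\subsection{Local densities}

For lattices $G$ and $L$ of ranks $m$ and $l$, with $G$ integral, put
\[
\Den(G,L)=\lim_{j\to\infty}f^{-jl(2m-l)}\,\#\{g\in\Hom_B(L,G/\varpi^jG): q(gx)\equiv q(x)\bmod \varpi^jA\text{ for all }x\in L\}.
\]
The next proposition is proved by the smoothness argument of Cho and Yamauchi \cite{CY}. For odd $p$ it is in \cite[Section 2]{LL}.

\begin{Prop}\label{den}
If $L$ has rank $l\le 2s$, then
\[
\Den(H^s,L)=\sum_{L'} f^{(l-2s)\ell(L'/L)}\prod_{s-\frac{l+t(L')}2<i\le s}(1-f^{-2i}),
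\]
where $L'$ runs over the integral lattices of $L\otimes_BE$ containing $L$.
\end{Prop}

\begin{proof}
Let $\Herm(L)$ be the $A$-module of hermitian forms on $L$ with $q(L)\subset A$. Their Gram matrices have diagonal entries in $A$ and other entries in $\delta^{-1}B$. Give $\Hom_B(L,H^s)$ and $\Herm(L)$ volume one. Then $\Den(H^s,L)$ is the density, at the given form, of the image measure under $g\mapsto q\circ g$. If $q\circ g$ is close to the given form, then $g$ extends to a split injection $L'\to H^s$ for a unique $L'$ as in the statement. Passing from $L$ to $L'$ multiplies the volume of $\Hom_B(L,H^s)$ by $f^{-2s\ell(L'/L)}$, and that of $\Herm(L)$ by $f^{-l\ell(L'/L)}$. It remains to show that the density of split injections of $L'$ is the stated product.

At a split injection $g$, the differential sends $g'$ to the form $x\mapsto\Tr h(g'x,gx)$. Since $H^s$ is self-dual, $h(g'x,gy)$ runs through all sesquilinear forms on $L'$ with values in $\delta^{-1}B$. Hence the differential is surjective, and the density is $f^{-l(4s-l)}$ times the number of solutions modulo $\varpi$. Since $\Tr(\pi\delta^{-1}B)=A$, the differential maps $\pi\Hom_B(L',H^s)$ onto the forms whose alternating form on $L'/\pi L'$ vanishes. These make up a subspace of dimension $l(l+1)/2$ in $\Herm(L')/\varpi$. So every injection $L'/\pi L'\to H^s/\pi H^s$ preserving the alternating forms lifts to exactly $f^{2sl-l(l+1)/2}$ solutions modulo $\varpi$.

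Write $l=2a+t$ with $t=t(L')$. Choosing the images of $a$ hyperbolic pairs, and then of a basis of the radical, we find that the number of such injections is
\[
\prod_{s-a<i\le s}(f^{2i}-1)f^{2i-1}\prod_{j=0}^{t-1}(f^{2(s-a)-j}-f^j)=f^{2sl-l(l-1)/2}\prod_{s-a-t<i\le s}(1-f^{-2i}).
\]
The powers of $f$ cancel.
\end{proof}

For $L$ of rank $n=2r$, define the polynomial
\[
\Den(X,L)=\sum_{L'\supset L\ \mathrm{integral}}X^{2\ell(L'/L)}\prod_{i=0}^{t(L')/2-1}(1-f^{2i}X^2).
\]
By Proposition \ref{den}, it is characterized by $\Den(f^{-s},L)=\Den(H^{r+s},L)/\Den(H^{r+s},H^r)$ for $s\ge0$. If $L\subset\bV$, it vanishes at $X=1$ by Lemma \ref{split}, and
\begin{equation}\label{dden}
\dDen(L):=-\frac{\mathrm d}{\mathrm dX}\Den(X,L)\Big|_{X=1}=\sum_{L'\supset L\ \mathrm{integral}}\mu(t(L')),\qquad
\mu(t)=2\prod_{i=1}^{t/2-1}(1-f^{2i}).
\end{equation}

\subsection{Extensions of a lattice of corank one}

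Let $M\subset\bV$ be a lattice of rank $n-1$. Its span $W$ is a nondegenerate hyperplane. For $0\ne x\in W^\perp$ put
\[
\cS(M,x)=\{M+B(x+y): y\in W/M\}.
\]
These are the lattices whose intersection with $W$ is $M$ and whose projection to $W^\perp$ is $Bx$. Only finitely many are integral. We call $(M,x)$ \emph{admissible} if $M$ is integral and $\ord q(x)\ge 1-d$.

\begin{Lem}\label{cancel}
If $(M,x)$ is admissible and $t(M)\ge3$, then the sum of $\mu(t(L))$ over the integral $L\in\cS(M,x)$ is zero.
\end{Lem}

The proof is given in Appendix \ref{appA}. The next proposition will be applied to the difference of the two sides of our formula. Describing a lattice by a norm generator and a projection is an idea borrowed from Beli's work on quadratic lattices \cite{Be}.

\begin{Prop}\label{unique}
Let $\Delta$ be a $\mathrm U(\bV)$-invariant function from the lattices of rank $n$ in $\bV$ to $\mathbb Q$ which vanishes on non-integral lattices. Assume that
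\begin{equation}\label{relation}
\sum_{L\in\cS(M,x)}\Delta(L)=\sum_{L\in\cS(M,\pi^{-1}x)}\Delta(L)
\end{equation}
for every admissible $(M,x)$. Then $\Delta=0$.
\end{Prop}

\begin{proof}
Suppose not. Among the lattices with $\Delta(L)\neq0$, consider those with $\ell(L^\vee/L)$ minimal. Among these, choose $L$ so that the fractional ideal generated by $q(L^\vee)$ is maximal, and choose $u\in L^\vee$ such that $q(u)$ generates it. By Lemma \ref{split}, $L^\vee$ is not integral, so $\ord q(u)\le-1$. Put
\[
W=u^\perp,\qquad M=L\cap W,\qquad x=u/(\delta q(u)).
\]
Since $L^\vee\cap W^\perp=Bu$, we have $L\in\cS(M,x)$. Moreover $\ord q(x)=-d-\ord q(u)\ge1-d$, so $(M,x)$ is admissible. The lattices on the right side of \eqref{relation} have larger volume than $L$, so that side vanishes. We get a contradiction if we show that every $L'\in\cS(M,x)$ with $\Delta(L')\ne0$ is isometric to $L$.

The lattice $L'$ has the same volume as $L$, so $q(L'^\vee)\subset q(u)A$ by the choice of $L$. Both $L^\vee$ and $L'^\vee$ meet $W^\perp$ in $Bu$ and project onto $M^\vee$. Thus
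\[
L^\vee=\{y+bu: y\in M^\vee,\ b\in\alpha(y)\}
\]
for a $B$-linear map $\alpha:M^\vee\to E/B$, and $L'^\vee$ is given in the same way by a map $\alpha'$. The form $q/q(u)$ is integral on $L^\vee$. Hence every $b\in\alpha(y)$ satisfies
\begin{equation}\label{glue}
b\in\delta^{-1}B,\qquad \Nm(b)\equiv -q(y)/q(u)\bmod A,
\end{equation}
and likewise for $\alpha'$. So $\alpha$ and $\alpha'$ have the same kernel, namely $\{y:q(y)\in q(u)A\}$. They therefore have the same image $\pi^{-j}B/B$, with $0\le j\le d$, and $\alpha'=\epsilon\alpha$ for some $\epsilon\in B^\times$. If $j=0$, then $L'=L$. Otherwise \eqref{glue} gives $\Nm(\epsilon)\in1+\varpi^jA$.

By \cite[Chapter V, Section 3]{Se}, the norm induces an injection $B^\times/(1+\pi^jB)\to A^\times/(1+\varpi^jA)$ for $1\le j<d$, and $\Nm(1+\pi^dB)=1+\varpi^dA$. So we may change $\epsilon$ modulo $\pi^j$ to achieve $\Nm(\epsilon)=1$. The isometry which is the identity on $W$ and $\epsilon$ on $W^\perp$ then takes $L^\vee$ to $L'^\vee$.
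\end{proof}

\section{The construction of the smooth Rapoport--Zink space}\label{sec3}

Let $\breve E$ and $k$ be the fraction field and the residue field of $\Bb$. Our functors are defined on noetherian $\Bb$-algebras in which $\pi$ is nilpotent. Their points may of course be pulled back to other rings, such as perfections. A \emph{formal $A$-module} is a formal $p$-divisible group with an action of $A$ which induces the structural action on the Lie algebra. Heights are taken relative to $A$.

\subsection{Quadratic forms on displays}\label{displays}

We recall what we need from \cite{Zi, ACZ}; see also \cite[Section 3.1]{KRZ}. Let $\sW(R)$ be the ring of Witt vectors of $R$ relative to $(A,\varpi)$, and let $\varphi$ be its Frobenius. Let $I(R)$ be the kernel of $\sW(R)\to R$, and let $\varphi_1:I(R)\to\sW(R)$ be the inverse of the Verschiebung.

A display over $R$ is a quadruple $\cP=(P,Q,\Phi,\Phi_1)$. Locally on $R$, the $\sW(R)$-module $P$ is a direct sum $T\oplus S$ of free modules with bases $(t_i)$ and $(s_j)$, and $Q=I(R)T\oplus S$. The maps $\Phi:P\to P$ and $\Phi_1:Q\to P$ are $\varphi$-linear, we have $\Phi_1(\xi v)=\varphi_1(\xi)\Phi(v)$ for $\xi\in I(R)$, and $(\Phi t_i,\Phi_1s_j)$ is again a basis. Let $\Psi$ be the matrix of this basis, and let $\Xi$ be the $(S,S)$-block of $\Psi^{-1}$. The display is \emph{nilpotent} if $\varphi^j(\Xi)\cdots\varphi(\Xi)\Xi\equiv0$ modulo $I(R)+\varpi\sW(R)$ for large $j$. Put
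\[
D=P/I(R)P,\qquad \Fil=Q/I(R)P.
\]
\begin{itemize}
\item[(D1)] Formal $A$-modules over $R$ are equivalent to nilpotent displays, with $\Lie X=D/\Fil$.
\item[(D2)] Let $R'\to R$ be surjective with kernel $\mathfrak a$ of square zero, and let $\cP'$ lift a nilpotent display $\cP$. Let $\hat I\subset\sW(R')$ and $\hat Q\subset P'$ be the preimages of $I(R)$ and $Q$. Extend $\varphi_1$ to $\hat I$ by $\varphi_1[a]=0$ for $a\in\mathfrak a$, and extend $\Phi_1$ to $\hat Q$ accordingly. Then $(P',\hat Q,\Phi_1)$ depends only on $\cP$, functorially. The lifts of $\cP$ correspond to the lifts of $\Fil$ to a direct summand of $D'=P'/I(R')P'$, and a morphism lifts if and only if it preserves these summands.
\item[(D3)] More generally, $D$ extends to a crystal on thickenings with $A$-divided powers.
\end{itemize}

\begin{Def}
A \emph{quadratic form on $\cP$} is a quadratic form $q:P\to\sW(R)$ such that $q(Q)\subset I(R)$ and $q(\Phi_1v)=\varphi_1(q(v))$ for $v\in Q$. It is \emph{perfect} if its polar form is perfect. Alternating forms on $\cP$ are defined in the same way.
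\end{Def}

Suppose that two displays carry perfect forms of either kind, and that in each of them $\Fil$ has half the rank of $D$. Then $\Fil$ is its own orthogonal complement. Since $\Phi_1(Q)$ generates $P$, it follows that the adjoint of a morphism between the two displays is again a morphism.

The following lemma is a variant of Zink's rigidity argument; compare \cite{BP}.

\begin{Lem}\label{crystal}
In the situation of \textup{(D2)}, let $q$ be a quadratic form on $\cP$. There is a unique quadratic form $\tilde q:P'\to\sW(R')$ lifting $q$ such that $\tilde q\circ\Phi_1=\varphi_1\circ\tilde q$ on $\hat Q$. The form $q$ lifts to a quadratic form on $\cP'$ if and only if $\tilde q$ vanishes on $\Fil'\subset D'$, and the lift is then $\tilde q$. The same holds for alternating forms.
\end{Lem}

\begin{proof}
We may work locally. Let $q'$ be any quadratic form on the module $P'$ which lifts $q$. Let $a$, $b$, $c$ be its families of coefficients on $T\times T$, $T\times S$, $S\times S$. The entries of $c$ lie in $\hat I$. Let $U(q')$ be the form whose coefficients in the basis $(\Phi t_i,\Phi_1s_j)$ are $\varpi\varphi(a)$, $\varphi(b)$, $\varphi_1(c)$. We have $\varphi=\varpi\varphi_1$ on $\hat I$. Expanding in the basis, we see that the required identity on $\hat Q$ is equivalent to $U(q')=q'$.

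The map $U$ is an affine self-map of the set of lifts of $q$. It suffices to show that its linear part, which acts on forms with coefficients in $\sW(\mathfrak a)$, is nilpotent. The module $\sW(\mathfrak a)$ is killed by a power of $\varpi$, so we may work modulo $\varpi\sW(\mathfrak a)$. There $\varphi$ and $I(R')$ act by zero. So the linear part depends only on $c$, and it replaces $c$ by $\varphi_1(c)\circ\Xi$. After $j+1$ steps, $c$ is replaced by $\varphi_1^{j+1}(c)\circ\varphi^j(\Xi)\cdots\Xi$, which vanishes for large $j$.

The second assertion follows from the first, and the proof for alternating forms is the same.
\end{proof}

In particular, two forms on a nilpotent display over a noetherian ring $R$ coincide if they coincide over $R_{\mathrm{red}}$. We refer to this as \emph{rigidity}.

\subsection{Main construction}\label{mc}

A \emph{hermitian module} of rank $n$ over $R$ is a triple $(X,\iota,q)$. Here $X$ is a formal $A$-module of dimension $n$ and height $2n$, the map $\iota:B\to\End(X)$ extends the action of $A$, and $q$ is a perfect quadratic form on the display of $X$ such that $q(\iota(b)v)=\Nm(b)q(v)$. We write
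\[
\theta=\pi\otimes1-1\otimes\pi\in B\otimes_AR,
\]
and consider the \emph{signature condition}:
\begin{equation}\label{sign}
\text{the cokernel of $\theta$ on $\Lie X$ is locally free of rank $n-1$.}
\end{equation}

Let $\cE$ be the Lubin--Tate formal $B$-module over $\Bb$, viewed as a formal $A$-module of height $2$, and let $\bE$ be its special fiber. Put $\sW_B(R)=B\otimes_A\sW(R)$. The display of $\bE$ is free of rank one over $\sW_B(k)$, with $Q=\pi P$. Since $k$ is algebraically closed, it has a generator $\be$ with $\Phi_1(\pi\be)=\be$. The formula
\[
\langle b_1\be,b_2\be\rangle=\Tr(b_1\bar b_2/\delta)
\]
defines a perfect alternating form on this display. As $\Fil$ has rank one, Lemma \ref{crystal} shows that it lifts to every infinitesimal deformation $X_0$ of the formal $A$-module $\bE$, and in particular to $\cE$. We obtain two kinds of hermitian modules of rank $2$.
\begin{enumerate}
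\item[(a)] $Y=\cE^2$, with $q(v_1,v_2)=\langle v_1,v_2\rangle$. Here $\theta$ kills $\Lie Y$.
\item[(b)] $\Hom_A(B,X_0)$, with $q(v)=\langle v(\pi),v(1)\rangle$. Its Lie algebra is free of rank one over $B\otimes_AR$, so \eqref{sign} holds.
\end{enumerate}
Our framing object is $\bX=Y_k^{r-1}\times\Hom_A(B,\bE)$. On $\Hom_B(\bE,\bX)\otimes\mathbb Q$ we define a hermitian form by $q(x)=q_{\bX}(x\be)$. Then $\Hom_B(\bE,Y_k)=H$. The last factor contributes the quaternion division algebra $\bD=\End_A(\bE)\otimes\mathbb Q$, with $E$ acting on the right and $q=\Nrd$. So this hermitian space is nonsplit, and we identify it with $\bV$.

\begin{Def}\label{defN}
Let $\cN(R)=\cN_n(R)$ be the set of isomorphism classes of $(X,\iota,q,\rho)$, where $(X,\iota,q)$ is a hermitian module of rank $n$ over $R$ satisfying \eqref{sign}, and $\rho:X_{R/\pi}\to\bX_{R/\pi}$ is a $B$-linear quasi-isogeny such that $\rho^*q_{\bX}=q$ over $R_{\mathrm{red}}$.
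\end{Def}

The group $\mathrm U(\bV)$ acts on $\cN$ by changing $\rho$.

\begin{Rmk}
If $p$ is odd, then $q$ is equivalent to its polar form, which is called a symmetrization in \cite[Section 2.1]{LL}. Condition \eqref{sign} amounts to the wedge and spin conditions. So $\cN$ is then the exotic smooth space of \cite{RSZ17, RSZ18, LL}.
\end{Rmk}

Let $R$ be a perfect $k$-algebra. Using $\rho$ and $\be$, we view the module $P$ of an $R$-point as a self-dual lattice in $\bV\otimes_B\sW_B(R)$ on which $q$ is integral. We write $\varphi$ for $1\otimes\varphi$. Then $\Phi_1=\pi^{-1}\varphi$, and
\begin{equation}\label{lattice}
Q=\pi P^\flat,\qquad\text{where }P^\flat=\varphi^{-1}(P).
\end{equation}
An element $x\in\bV$ defines a homomorphism $\bE_R\to X$ if and only if $x\in P$, or equivalently $x\in P^\flat$. The image of $\theta$ on $\Lie X=P/\pi P^\flat$ is isomorphic to $(P+P^\flat)/P^\flat$.

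\begin{Thm}\label{smooth}
The functor $\cN$ is represented by a formal scheme which is locally formally of finite type and formally smooth of relative dimension $n-1$ over $\Bb$.
\end{Thm}

\begin{proof}
Let $\cM$ be the moduli space of triples $(X,\iota,\rho)$ with $\rho$ of height zero. It is a formal scheme, locally formally of finite type over $\Bb$, by \cite[Theorem 2.16 and Proposition 2.9]{RZ}. Let $\cM'\subset\cM$ be the subfunctor on which there is a quadratic form $q$ on the display with $q=\rho^*q_{\bX}$ over $R_{\mathrm{red}}$. Such a form is perfect. By rigidity it is unique and satisfies $q(\iota(b)v)=\Nm(b)q(v)$. Because of the uniqueness, its existence can be tested Zariski locally and after a finite faithfully flat base change.

\emph{Step 1: $\cM'$ is representable.} Locally on $\cM_{\mathrm{red}}$, choose $c$ such that $\varpi^c\rho^*q_{\bX}$ has Witt vectors as coefficients. Over a perfect ring, $\rho^*q_{\bX}$ is a form on the display exactly when it is integral, that is, when the first $c$ components of these Witt vectors vanish. Hence the geometric points of $\cM'$ make up a closed subset $\Sigma$ of $\cM_{\mathrm{red}}$. We show that $\cM'$ is a closed formal subscheme of the completion of $\cM$ along $\Sigma$.

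Let $\Spec R_0$ be a small affine open in an infinitesimal neighborhood of $\Sigma$. The form exists over $(R_{0,\mathrm{red}})^{1/f^c}$. This ring is the reduction of a finite free $R_0$-algebra $R_1$, obtained by adjoining $f^c$-th roots of a finite set of generators. By descent, it suffices to show that $\cM'$ cuts out a closed subscheme of $\Spec R_1$.

Let $\mathfrak n$ be the nilradical of $R_1$. We construct ideals $\mathfrak n^j\subset J_j\subset\mathfrak n$ such that the form exists over an $R_1/\mathfrak n^j$-algebra $R$ if and only if $J_jR=0$. Take $J_1=\mathfrak n$. Given $J_j$, apply Lemma \ref{crystal} to $R_1/\mathfrak nJ_j\to R_1/J_j$, and let $J_{j+1}/\mathfrak nJ_j$ be generated by the coefficients of $\tilde q|_{\Fil'}$. The form exists over $R_1/J_{j+1}$. Conversely, suppose that it exists over an $R_1/\mathfrak n^{j+1}$-algebra $R$. Then $J_jR\subset\mathfrak n^jR$, so $\mathfrak nJ_jR=0$. By uniqueness the form is the base change of $\tilde q$, whence $J_{j+1}R=0$. Since $\mathfrak n$ is nilpotent, this completes Step 1.

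\emph{Step 2: $\cN$ is closed in $\cM'$.} At a geometric point of $\cM'$, the operator $\theta$ is nonzero on $\Lie X$. Otherwise $P=P^\flat$ would descend to an integral self-dual lattice in $\bV$, contrary to Lemma \ref{split}. So \eqref{sign} is equivalent to the closed condition $\wedge^2(\theta\mid\Lie X)=0$.

\emph{Step 3: deformations.} The module $D$ is locally free of rank $n$ over $B\otimes_AR$, as one checks at geometric points. Hence $D^+=\theta D$ is a direct summand of rank $n$, on which $\iota(\pi)$ acts as the scalar $\bar\pi$. As $\Nm(\theta)=0$, the form $q$ vanishes on $D^+$. Thus $D^+$ and $\Fil$ are both Lagrangian, and \eqref{sign} says that
\[
\Fil^+:=\Fil\cap D^+=(\Fil+D^+)^\perp
\]
is the orthogonal complement of a direct summand of rank $n+1$. In particular $\Fil^+$ is a direct summand of corank one in $D^+$.

Conversely, let $\Fil^+$ be any direct summand of corank one in $D^+$. In the hyperbolic plane $(\Fil^+)^\perp/\Fil^+$ there is a unique isotropic line complementary to $D^+/\Fil^+$. Its preimage $\Fil$ is a Lagrangian satisfying \eqref{sign}. It is stable under $B$. Indeed, if $v$ generates $\Fil/\Fil^+$, then $\theta v\in D^+$ is orthogonal to $\Fil^+$, and $(\theta v,v)=\Tr(\theta)q(v)=0$. So $\theta v\in\Fil^\perp=\Fil$.

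By (D2) and Lemma \ref{crystal}, the lifts of a point of $\cN$ along a square-zero thickening therefore correspond to the lifts of the hyperplane $\Fil^+\subset D^+$. This proves the theorem.
\end{proof}

We denote by $\cL$ the line bundle $D^+/\Fil^+=\theta\Lie X$ on $\cN$.

\subsection{Special cycles}

For $x\in\bV$, let $\cZ(x)\subset\cN$ be the locus where $\rho^{-1}\circ x$ lifts to a homomorphism $\cE\to X$. It is a closed formal subscheme \cite[Proposition 2.9]{RZ}, and we denote its ideal by $\cI_x$. For a subset $M\subset\bV$ put $\cZ(M)=\bigcap_{x\in M}\cZ(x)$. It is empty unless $q(M)\subset A$. By the generic fiber of a formal scheme at a closed point we mean the spectrum of the completed local ring with $\pi$ inverted.

\begin{Prop}\label{divisor}
\begin{enumerate}
\item Let $K/\breve E$ be finite, let $x_1,\dots,x_j\in\bV$ be linearly independent, and let $z$ be an $\cO_K$-point of $\bigcap_i\cZ(x_i)$. Then $j\le n-1$, and the tangent space at $z$ of the generic fiber of $\bigcap_i\cZ(x_i)$ has dimension $n-1-j$.
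\item For $x\ne0$, the cycle $\cZ(x)$ is an effective Cartier divisor, and $\cO(\cZ(x))|_{\cZ(x)}\cong\cL|_{\cZ(x)}$.
\item We have $\cI_{\pi x}+\cI_x^2=\pi\cI_x+\cI_x^2$.
\end{enumerate}
\end{Prop}

\begin{proof}
Fix a generator $\omega$ of $\Fil(\cE)=\theta D(\cE)$. On a square-zero thickening of a point of $\cZ(x)$, the crystalline lift of $x$ maps $\omega$ into $D^+$. By (D2), $x$ lifts if and only if $x(\omega)\in\Fil^+$.

(1) Evaluating the crystals on $\cO_K\to\cO_K/\varpi$, we see that $\rho$ induces an isomorphism $\bV\otimes_BD(\cE)_K\cong D(X)_K$. So the vectors $x_i(\omega)\in\Fil^+$ are linearly independent over $K$. The lifts of $z$ to $\cO_K[\varepsilon]/(\varepsilon^2)$ form the module $\Hom(\Fil^+,\cL)$, and such a lift lies in $\cZ(x_i)$ exactly when it kills $x_i(\omega)$. This proves (1).

(2) On the first-order neighborhood of $\cZ(x)$, the image of $x(\omega)$ in $\cL$ has zero locus $\cZ(x)$. It therefore defines a surjection $\cL^{-1}|_{\cZ(x)}\to\cI_x/\cI_x^2$, so $\cI_x$ is locally principal. By (1), $\cI_x$ is nonzero in every completed local ring of $\cN$. Since these rings are regular, $\cI_x$ is invertible and the surjection is an isomorphism.

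(3) This follows from $(\pi x)(\omega)=\bar\pi\cdot x(\omega)$.
\end{proof}

\begin{Lem}\label{reduce}
For a sublattice $H^{r-1}\subset\bV$, there is an isomorphism $\cZ(H^{r-1})\cong\cN_2$. For $x$ orthogonal to $H^{r-1}$, it identifies $\cZ(H^{r-1})\cap\cZ(x)$ with the special cycle of $x$ on $\cN_2$.
\end{Lem}

\begin{proof}
By Witt's theorem we may assume that $H^{r-1}=\Hom_B(\bE,Y_k^{r-1})$. At a point of $\cZ(H^{r-1})$ we have a homomorphism $g:Y^{r-1}\to X$, which is isometric by rigidity. So its adjoint satisfies $g^*g=1$, and $X$ is an orthogonal product $Y^{r-1}\times X'$. Since $\theta$ kills $\Lie Y$, the factor $X'$ satisfies \eqref{sign} in rank $2$. The map $X\mapsto X'$ is inverse to $X'\mapsto Y^{r-1}\times X'$.
\end{proof}

\begin{Lem}\label{typeone}
Let $X$ be an $\cO_K$-point of $\cN$, with $K/\breve E$ finite. If $M=\Hom_B(\cE,X)$ is a lattice of rank $n-1$, then $t(M)=1$.
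\end{Lem}

\begin{proof}
For $x\in M$ define $x^*:X\to\cE$ by $\langle x^*v,w\rangle=(v,xw)$. Evaluating on $\be$ shows that $x^*y=\delta h(y,x)$ in $\End_B(\cE)=B$. Identify the Tate module of $\cE$ with $B$, and let $T\cong B^n$ be that of $X$.

A $B$-linear homomorphism over $\cO_K$ which is divisible by $\pi$ on Tate modules kills the $\pi$-torsion, by flatness, and so is divisible by $\pi$. Moreover, $x^*$ is divisible by $\pi$ only if $x$ is. Therefore $M/\pi M$ embeds as a hyperplane in $T/\pi T$, and $x\mapsto x^*$ embeds it in the dual of $T/\pi T$. The radical of $\delta h$ modulo $\pi$ consists of the functionals $x^*$ which vanish on that hyperplane. So $t(M)\le1$, and $t(M)$ is odd.
\end{proof}

\section{The special fiber}\label{sec4}

\subsection{Geometric points and properness}

The argument in the next lemma is that of \cite{RTW}, which does not depend on $p$. For a $B$-lattice $\Lambda$ we write $\Lambda_R=\Lambda\otimes_B\sW_B(R)$.

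\begin{Lem}\label{vertex}
Consider a point of $\cN$ over an algebraically closed field $K$. Put $\Lambda=\bV\cap P$ and $T_j=P^\flat+\varphi P^\flat+\dots+\varphi^jP^\flat$. Then $\Lambda$ is an integral lattice of rank $n$ with $\pi\Lambda^\vee\subset\Lambda$. There is an $m\ge1$ such that $\ell(T_j/T_{j-1})=1$ for $1\le j\le m$ and $T_m=\Lambda_K^\vee$.
\end{Lem}

\begin{proof}
By \eqref{sign} we have $\ell(T_1/T_0)=1$, and hence $\ell(T_j/T_{j-1})\le1$ for all $j$. The $T_j$ lie in a fixed $\varphi$-stable lattice, so there is a least $m$ with $\varphi T_m=T_m$. The lattice $T_m$ descends to a lattice in $\bV$. Its dual $\bigcap_{j\ge0}\varphi^jP^\flat$ has $\varphi$-invariants $\Lambda$. Thus $T_m=\Lambda_K^\vee$.

For $1\le j<m$, the lattices $T_j\ne\varphi T_j$ both contain $\varphi T_{j-1}$ with colength one, so $T_j\cap\varphi T_j=\varphi T_{j-1}$. Hence a $\varphi$-stable lattice contained in $T_j$ is contained in $T_{j-1}$. Starting from $\pi T_m\subset T_{m-1}$, we get $\pi T_m\subset P^\flat$, that is, $\pi\Lambda^\vee\subset\Lambda$.
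\end{proof}

It follows that $\Omega=\Lambda^\vee/\Lambda$, with the form $\varpi q$ modulo $\varpi$, is a quadratic space of dimension $2m$ over $\kappa$ with perfect polar form. The subspace $U=P^\flat/\Lambda_K$ of $\Omega\otimes K$ is Lagrangian, and it contains no nonzero vector of $\Omega$.

\begin{Prop}\label{proper}
If $M\subset\bV$ is a lattice of rank $n-1$, then $\cZ(M)_k$ is a proper $k$-scheme. If $L\subset\bV$ is a lattice of rank $n$, then $\cZ(L)$ is a proper scheme over $\Bb/\pi^j$ for some $j$.
\end{Prop}

\begin{proof}
Let $W$ be the span of $M$. An integral lattice containing $M$ projects to $W$ inside $M^\vee$, so its projection to $W^\perp$ is bounded as well. Hence all such lattices lie in a fixed lattice $L_0$. By Lemma \ref{vertex}, every $k$-point of $\cZ(M)$ satisfies $\pi (L_0^\vee)_k\subset P\subset\pi^{-1}(L_0)_k$. Bounded quasi-isogenies form a projective scheme \cite[2.22]{RZ}. So the reduced subscheme of $\cZ(M)$ is projective.

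To see that $\cZ(M)_k$ is a scheme, we show that an ideal of definition is nilpotent in each of its completed local rings. It suffices to show that this ideal is killed by every local $k$-homomorphism to $k[[u]]$. Such a homomorphism gives a triple $(X,\iota,q)$ over $k[[u]]$ and $n-1$ independent $B$-linear homomorphisms $\bE\to X$. At the geometric generic point, the isocrystal of $X$ thus contains that of $\bE^{n-1}$. The quotient has rank one over $\sW_B[1/\pi]$, so it is isoclinic, and its slope is that of $\bE$ because $\dim X=n$. Hence $X$ is isoclinic at both points. By the isogeny theorem \cite[Theorem 2.17]{dJO}, an isoclinic $p$-divisible group over $k[[u]]$ is isogenous to a constant one. So $\rho$ extends to $k[[u]]$, and by rigidity the extension respects $\iota$ and $q$. Our homomorphism therefore comes from a morphism $\Spec k[[u]]\to\cN$, and it kills the ideal of definition because $k[[u]]$ is reduced.

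Finally, $L$ contains a lattice $M$ of rank $n-1$, and the generic fibers of $\cZ(L)$ are empty by Proposition \ref{divisor}(1).
\end{proof}

\subsection{Curves in the special fiber}

Let $C$ be a smooth connected projective curve over $k$ with a morphism to $\cN$. For $0\ne x\in\bV$, let $\Int_C(x)$ be the degree of $\cO(\cZ(x))$ on $C$. Put $\Int_C(0)=\deg\cL|_C$. We take Fourier transforms on $\bV$ with respect to $\psi((x,u))$.

\begin{Thm}\label{fourier}
The function $\Int_C$ has compact support and is invariant under translation by the lattice $\Lambda=\{x: C\text{ maps into }\cZ(x)\}$, which has rank $n$. Its Fourier transform vanishes at every $u\in\bV$ with $q(u)\notin A$.
\end{Thm}

\begin{proof}
The lattice $\Lambda$ is the one attached by Lemma \ref{vertex} to a geometric generic point of $C$. Let $\Omega$ and $m$ be as above. In this proof $(\ ,\ )$ denotes the polar form of $\Omega$. Let $K$ be the perfection of the function field of $C$. For a closed point $c\in C$, let $v_c$ be the extension to $K$ of the normalized valuation at $c$. Degrees of line bundles on the perfection $C^{\mathrm{perf}}$ are computed with these valuations.

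\emph{Step 1: two subbundles.} Let $\Spec R$ be an affine open of $C^{\mathrm{perf}}$. Then $\Lambda_R\subset P^\flat\subset\Lambda_R^\vee$, and $U=P^\flat/\Lambda_R$ is its own orthogonal complement in $\Omega\otimes R$. So $U$ is saturated. As $R$ is a Pr\"ufer domain, $U$ is a Lagrangian subbundle. The sum $U+\varphi U$ has rank $m+1$ at every point, so it is a subbundle too. By \eqref{lattice},
\begin{equation}\label{LU}
\cL\cong(U+\varphi U)/U\qquad\text{on }C^{\mathrm{perf}}.
\end{equation}

By Lemma \ref{vertex} and duality, $U\cap\varphi U\cap\dots\cap\varphi^{m-1}U$ is generically a line. Write a generator as $\varphi^{m-1}w$ with $w\in\Omega\otimes K$. Then $w,\dots,\varphi^{m-1}w\in U_K$. The space $U_K$ contains no nonzero vector of $\Omega$, hence no nonzero $\varphi$-stable subspace. So $w,\dots,\varphi^mw$ are linearly independent. Put
\[
w_j=w\wedge\varphi w\wedge\dots\wedge\varphi^{j-1}w.
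\]
Then $w_m$ and $w_{m+1}$ are nonzero rational sections of $\det U$ and $\det(U+\varphi U)$. Moreover $(w,u)\ne0$ for $0\neq u\in\Omega$, since otherwise $u\in U_K^\perp=U_K$. For a vector in an exterior power of $\Omega\otimes K$, let $v_c$ denote the least valuation of its coordinates. Then \eqref{LU} gives
\begin{equation}\label{degL}
\deg\cL|_C=\sum_c\bigl(v_c(w_{m+1})-v_c(w_m)\bigr).
\end{equation}

\emph{Step 2: the multiplicities.} If $x\notin\Lambda^\vee$, then $C$ does not meet $\cZ(x)$. If $x\in\Lambda$, then $\Int_C(x)=\deg\cL|_C$ by Proposition \ref{divisor}(2). Let $x\in\Lambda^\vee\setminus\Lambda$. We claim that the multiplicity of $\cZ(x)$ at $c$ is
\begin{equation}\label{mult}
n_c(x):=v_c(x\wedge w_m)-v_c(w_m),
\end{equation}
which is the order of vanishing of $x$ as a section of $(\Omega\otimes\cO)/U$.

The element $y=\pi x\in\Lambda$ is a homomorphism $\bE\to X$ over $C$, and $\cZ(x)$ is the locus where $y$ kills $\bE[\pi]$. This subgroup is the kernel of the $f$-power Frobenius. So the locus is defined by $\Lie(y)=0$. Indeed, a homomorphism with zero derivative factors through the $p$-power Frobenius. For $1<p^i<f$, every $A$-linear homomorphism $\bE^{(p^i)}\to X$ again has zero derivative, since $\kappa$ acts on the two Lie algebras through different embeddings in $k$. Now $\Lie(y)$ is the class of $\pi x$ in $P/\pi P^\flat$. Multiplication by $\pi$ gives an injection
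\[
(\Omega\otimes R)/U=\Lambda^\vee_R/P^\flat\longrightarrow P/\pi P^\flat.
\]
Its cokernel $P/\pi\Lambda_R^\vee$ is an extension of $\varphi U$ by $(\Lambda/\pi\Lambda^\vee)\otimes R$, and so is projective over $R$. The injection is therefore split, which proves the claim.

Thus $\Int_C$ is a function on $\Omega$, extended by zero, and its Fourier transform is supported on $\Lambda^\vee$. Let $\psi_0(a)=\psi(a/\varpi)$, a nontrivial character of $\kappa$. It remains to prove that
\begin{equation}\label{goal}
\deg\cL|_C+\sum_c\ \sum_{0\ne x\in\Omega}n_c(x)\psi_0((x,u))=0\qquad\text{for anisotropic }u\in\Omega.
\end{equation}

\emph{Step 3: a local identity.} Fix $c$ and write $v=v_c$. The sets $\{u\in\Omega:v((w,u))\ge\alpha\}$ are subspaces. So there are a complete flag $0=\Omega_0\subset\dots\subset\Omega_{2m}=\Omega$ and numbers $\alpha_1\le\dots\le\alpha_{2m}$ such that $v((w,u))=\alpha_s$ for $u\in\Omega_{s-1}^\perp\setminus\Omega_s^\perp$. With $\beta_s=\alpha_{s+1}-\alpha_s$, this reads
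\begin{equation}\label{vwu}
v((w,u))=\alpha_1+\sum_{s=1}^{2m-1}\beta_s\mathbf 1_{\Omega_s^\perp}(u)\qquad(u\ne0).
\end{equation}
Let $(x_i)$ be any basis of $\Omega$ adapted to the flag, and write $w=\sum a_ix_i$. Every element of $a_i+\sum_{i'>i}\kappa a_{i'}$ has valuation $\alpha_i$. By Moore's formula \cite[Section 1.3]{Go}, the coordinate of $w_j$ with indices $i_1<\dots<i_j$ is
\[
\pm\prod_{s=1}^j\ \prod_{c_{s+1},\dots,c_j\in\kappa}(a_{i_s}+c_{s+1}a_{i_{s+1}}+\dots+c_ja_{i_j}).
\]
Its valuation is $\sum_sf^{j-s}\alpha_{i_s}$. We draw three consequences.
\begin{enumerate}
\item[(i)] We have $v(w_j)=\sum_{s=1}^jf^{j-s}\alpha_s$. Hence $v(w_{m+1})-v(w_m)=f^m\alpha_1+\sum_{s=1}^mf^{m-s}\beta_s$.
\item[(ii)] A given $x\in\Omega_i\setminus\Omega_{i-1}$ may be taken as $x_i$. Then $v(x\wedge w_m)$ is the least valuation of a coordinate of $w_m$ whose indices avoid $i$. Hence $n_c(x)=\sum_{s=1}^mf^{m-s}\beta_s\mathbf 1_{\Omega_s}(x)$.
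\item[(iii)] Let $s>m$ and $\beta_s>0$. A coordinate of $w_m$ of least valuation has all its indices at most $s$. So the fiber $U(c)$ lies in $\Omega_s\otimes k$, and $\Omega_s^\perp\subset U(c)^\perp=U(c)$ is totally isotropic.
\end{enumerate}
Let $u$ be anisotropic. By (iii), the terms with $s>m$ in \eqref{vwu} vanish. So (ii) and (i) give
\[
\sum_{x\ne0}n_c(x)\psi_0((x,u))=\sum_{s=1}^mf^{m-s}\beta_s\bigl(f^s\mathbf 1_{\Omega_s^\perp}(u)-1\bigr)
=f^mv_c((w,u))-\bigl(v_c(w_{m+1})-v_c(w_m)\bigr).
\]
Now sum over $c$. The divisor of the nonzero function $(w,u)$ has degree zero, so \eqref{degL} yields \eqref{goal}.
\end{proof}

\section{Comparison of the two sides and final formulas}\label{sec5}

\subsection{Intersection numbers}

Let $L\subset\bV$ be a lattice with basis $x_1,\dots,x_n$. The derived tensor product of the $\cO_{\cZ(x_i)}$ is represented by the Koszul complex $K_\bullet$ of $\bigoplus_i\cI_{x_i}\to\cO_{\cN}$. Its homology sheaves are coherent on the proper scheme $\cZ(L)$. So we can define
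\[
\Int(L)=\chi(\cN,K_\bullet),
\]
using lengths over $\Bb$. The next lemma is the analogue of Howard's linear invariance \cite{Ho}.

\begin{Lem}\label{invariance}
The number $\Int(L)$ does not depend on the basis.
\end{Lem}

\begin{proof}
Let $\cI$ be the ideal of $\cZ(L)$. For $a\ge n$, the subcomplex of $K_\bullet$ with terms $\cI^{a-i}K_i$ is locally the degree $a$ part of the Koszul complex of the Rees algebra $\bigoplus_a\cI^a$ on generators of its irrelevant ideal. The homology of the latter complex is finitely generated and killed by that ideal. Since $\cZ(L)$ is quasi-compact, the subcomplex is acyclic for large $a$. By Proposition \ref{divisor}(2), the restriction of $K_i$ to $\cZ(L)$ is a sum of $\binom ni$ copies of $\cL^{-i}$. Therefore
\[
\Int(L)=\sum_{i=0}^n(-1)^i\binom ni\sum_{0\le j<a-i}\chi\bigl(\cZ(L),\cL^{-i}\otimes\cI^j/\cI^{j+1}\bigr)
\]
for all large $a$. The right side does not involve the basis.
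\end{proof}

In particular $\Int$ is invariant under $\mathrm U(\bV)$. It vanishes on non-integral lattices.

\subsection{The case of rank two}

Here $\bV=\bD$, and the maximal order $\cO_\bD$ is the set of all $x$ with $q(x)\in A$. For odd $p$ the relation with the Lubin--Tate space is due to \cite{RSZ17}. The polynomials $e_x$ below define the quasi-canonical liftings of Gross \cite{Gr}.

\begin{Prop}\label{ranktwo}
If $n=2$, then $\Int(L)=\dDen(L)$.
\end{Prop}

\begin{proof}
\emph{The points.} In Lemma \ref{vertex} we must have $m=1$, and hence $\Lambda=\cO_\bD$. The space $\Omega$ is the quadratic extension of $\kappa$ with its norm form, and a $k$-point is determined by one of the two isotropic lines of $\Omega\otimes k$. The isometry $x\mapsto\pi x\pi^{-1}$ preserves $\cO_\bD$ and exchanges these lines. So $\cN(k)$ consists of the framing point $z$ and its image under this isometry. Since $\mu(2)=2$, it suffices to show, for $L\subset\cO_\bD$, that the contribution of $z$ to $\Int(L)$ is the number of lattices between $L$ and $\cO_\bD$.

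Let $\Spf\breve A[[t]]$ be the deformation space of the formal $A$-module $\bE$, where $\breve A=\sW(k)$. The map $X_0\mapsto\Hom_A(B,X_0)$ is injective on tangent spaces, by (D2). So it identifies the component of $z$ with $\Spf\Bb[[t]]$, and $\cZ(x)$ becomes the locus where $x$ lifts to a homomorphism $\cE\to X_0$.

\emph{The divisors.} Let $0\neq x\in\cO_\bD$ and $a=\ord q(x)$. By Propositions \ref{proper} and \ref{divisor}(1), $\cZ(x)$ is defined by a distinguished polynomial $g_x(t)$ with simple roots. Taking kernels gives a bijection between these roots and the $A$-submodules of order $f^a$ in the geometric generic fiber of $\cE$. Indeed, $\bE$ has only one subgroup of order $f^a$, so each quotient of $\cE$ by such a submodule is a deformation of $\bE$, with the quotient map lifting $x$, in exactly one way. Hence $\deg g_x=1+f+\dots+f^a$. Put $g_x=1$ for $x\notin\cO_\bD$. Then $e_x=g_x/g_{x\pi^{-1}}$ is a distinguished polynomial of degree $f^a$.

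We claim that $e_x$ is an Eisenstein polynomial. Suppose that $a=0$, so that $X_0\cong\cE$ at the root of $e_x$. If this root were divisible by $\varpi$, then $\cE$ would be constant over the $k$-algebra $\Bb/\varpi$. Its endomorphism $\pi$ would be constant too, and so would act by zero on the Lie algebra, which is false. Suppose that $a\ge1$, and put $g=g_{x\pi^{-1}}$ and $\mathfrak m=(\pi,t)$. Proposition \ref{divisor}(3) gives $(e_x,g)=(\pi,g)$. If $a=1$, this ideal is $\mathfrak m$. If $a\ge2$, then $g\in\mathfrak m^2$. In both cases $e_x\notin\mathfrak m^2$, which proves the claim.

\emph{The intersections.} Write $L=x\pi^aB+y\pi^bB$, where $x,y$ is a $B$-basis of $\cO_\bD$. We claim that
\begin{equation}\label{min}
\ell\bigl(\Bb[[t]]/(e_{x\pi^i},e_{y\pi^j})\bigr)=f^{\min(i,j)}.
\end{equation}
For two Eisenstein polynomials, this length is the smaller of the two degrees, provided that either the degrees differ or the constant terms differ modulo $\pi^2$. So let $i=j$. We have $y=\gamma x$ with $\gamma\in\cO_\bD^\times$, and the residue class $\gamma_0$ of $\gamma$ is not in $\kappa$. The element $\gamma$ acts on $\Lie\bE$ and $\Fil(\bE)$ through the two conjugates of $\gamma_0$. So it acts on $\breve A[[t]]$ by $t\mapsto\zeta t$ modulo $(\varpi,t^2)$, where $\zeta=\gamma_0^{\pm(f-1)}\neq1$. This action matches the roots of $e_{x\pi^i}$ with those of $e_{y\pi^i}$. All these roots have smaller valuation than $\varpi$. Hence the ratio of the two constant terms reduces to $\zeta^{\pm f^i}\ne1$, and \eqref{min} follows.

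The contribution of $z$ is therefore $\sum_{i=0}^a\sum_{j=0}^bf^{\min(i,j)}$. On the other hand, the lattices between $L$ and $\cO_\bD$ are the lattices $x\pi^iB+(y\pi^{b-j}+xc)B$, where $0\le i\le a$, $0\le j\le b$, and $c\in B/\pi^i$ is killed by $\pi^j$. Their number is the same sum.
\end{proof}

\subsection{The final formulas}

We can now complete the proof of Theorem \ref{main}.

\begin{Thm}\label{final}
For every lattice $L$ of rank $n$ in $\bV$, we have $\Int(L)=\dDen(L)$.
\end{Thm}

\begin{proof}
Put $\Delta=\Int-\dDen$. Fix an integral lattice $M\subset\bV$ of rank $n-1$ with span $W$, and let $v$ range over $\bV\setminus W$. The letter $M'$ will denote an integral lattice in $W$ containing $M$. By \eqref{dden},
\begin{equation}\label{analytic}
\dDen(M+Bv)=\sum_{M'}\partial_{M'}(v),\qquad\text{where}\quad
\partial_{M'}(v)=\sum_{\substack{L'\ \mathrm{integral}\\ L'\cap W=M',\ v\in L'}}\mu(t(L')).
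\end{equation}

\emph{Step 1: decomposition of the intersection number.} Put $Z=\cZ(M)$. For a coherent sheaf $\cF$ on $Z$, let $\cF\cdot\cZ(v)$ be the Euler characteristic of the complex $\cF\otimes\cI_v\to\cF$. It is finite by Proposition \ref{proper}, and it is additive in $\cF$. If $\mathcal H_i$ are the homology sheaves of the Koszul complex of a basis of $M$, then
\[
\Int(M+Bv)=\sum_i(-1)^i\,\mathcal H_i\cdot\cZ(v).
\]
By Proposition \ref{divisor}(1), the generic fibers of $Z$ are reduced of dimension zero. Together with Proposition \ref{proper}, this shows that the quotient of $\cO_Z$ by its $\pi$-power torsion is a reduced finite flat $\Bb$-algebra. Let $\Gamma$ run over its irreducible components. At the generic point of $\Gamma$ the Koszul complex resolves the residue field. Hence, in the Grothendieck group of coherent sheaves on $Z$, the class $\sum(-1)^i[\mathcal H_i]$ is the sum of $\sum_\Gamma[\cO_\Gamma]$ and a class coming from $Z_k$.

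Let $\cF$ be coherent on the proper $k$-scheme $Z_k$. Put $\xi_v=c_1(\cO(\cZ(v)))$ and $\lambda=c_1(\cL)$. By the Riemann--Roch theorem \cite[Theorem 18.3]{Fu}, there is a rational cycle class $\tau(\cF)$ on $Z_k$ such that
\[
\cF\cdot\cZ(v)=\deg\bigl((1-e^{-\xi_v})\cap\tau(\cF)\bigr).
\]
Any class of the form $\xi_v\cap\alpha$ is supported on $\cZ(v)$, where $\cO(\cZ(v))\cong\cL$. Hence $\xi_v^{j+1}\cap\alpha=\lambda^j\xi_v\cap\alpha$. So $\cF\cdot\cZ(v)$ is the degree of $\xi_v$ on the one-dimensional component of $\frac{1-e^{-\lambda}}{\lambda}\cap\tau(\cF)$, and this component does not depend on $v$.

For each $\Gamma$, the set $M_\Gamma=\{x:\Gamma\subset\cZ(x)\}$ is one of the lattices $M'$, by Proposition \ref{divisor}(1). It has type $1$ by Lemma \ref{typeone}. Let $I_{M'}(v)$ be the sum of $\cO_\Gamma\cdot\cZ(v)$ over the $\Gamma$ with $M_\Gamma=M'$. This sum depends on $M'$ but not on $M$. We have shown that
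\begin{equation}\label{geometric}
\Int(M+Bv)=\sum_{t(M')=1}I_{M'}(v)+\sum_Ca_C\Int_C(v),
\end{equation}
where $C$ runs over the normalizations of finitely many curves in $Z_k$, and the $a_C\in\mathbb Q$ do not depend on $v$.

\emph{Step 2: the horizontal terms agree.} Suppose that $t(M)=1$, so that $M$ contains $H^{r-1}$. If $L=M+Bv$ is integral, then $L=H^{r-1}\perp L_2$, and $\dDen(L)=\dDen(L_2)$ by \eqref{dden}. By Lemma \ref{reduce}, the $n-2$ equations of $\cZ(H^{r-1})$ cut out a subscheme of codimension $n-2$, so they form a regular sequence. Hence $\Int(L)=\Int(L_2)$. Proposition \ref{ranktwo} now gives $\Delta(M+Bv)=0$, and this also holds if $L$ is not integral.

Moreover $Z$ has at most two closed points, so there are no curves in \eqref{geometric}, and every $M'$ has type $1$. Therefore $\sum_{M'}I_{M'}=\sum_{M'}\partial_{M'}$. This holds for every $M$ of type $1$. By induction on $\ell(M^\vee/M)$, we obtain $I_M=\partial_M$ for all such $M$.

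\emph{Step 3: the vertical terms.} For arbitrary $M$, subtracting \eqref{analytic} from \eqref{geometric} now gives
\begin{equation}\label{difference}
\Delta(M+Bv)=\sum_Ca_C\Int_C(v)-\sum_{t(M')\ge3}\partial_{M'}(v).
\end{equation}
Let $(M,x)$ be admissible. Each function $g$ on the right side is invariant under $M$. We claim that it satisfies
\begin{equation}\label{each}
\sum_{y\in W/M}g(x+y)-\sum_{y\in W/M}g(\pi^{-1}x+y)=0.
\end{equation}

For $g=\partial_{M'}$, the left side is $[M':M]$ times the sum of $\mu(t(L'))$ over the integral $L'\in\cS(M',x)$. It vanishes by Lemma \ref{cancel}.

For $g=\Int_C$, consider the function $x'\mapsto\int_Wg(x'+y)\,dy$ on $W^\perp$. Its Fourier transform is a multiple of the restriction to $W^\perp$ of that of $g$. By Theorem \ref{fourier}, it is supported on the lattice $\{u\in W^\perp:q(u)\in A\}$. So the function is constant on the dual lattice, which is $\{x'\in W^\perp:\ord q(x')\ge-d\}$. This lattice contains both $x$ and $\pi^{-1}x$, and \eqref{each} follows.

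Thus $\Delta$ satisfies \eqref{relation}, and $\Delta=0$ by Proposition \ref{unique}.
\end{proof}

We turn to odd rank. Let $V$ be any hermitian space of odd dimension $n-1$. There is an $\epsilon\in A^\times$ such that $\bV\cong V\perp Ex_0$ with $q(x_0)=\epsilon$. Put $\cN^\circ=\cZ(x_0)$. For odd $p$, Yao \cite{Yao} identified such a divisor with two copies of the exotic smooth space of odd rank, and the reduction below is his.

\begin{Cor}\label{odd}
The formal scheme $\cN^\circ$ is formally smooth of relative dimension $n-2$, and $\cZ^\circ(x)=\cZ(x)\cap\cN^\circ$ is a Cartier divisor on it for $0\ne x\in V$. Let $L\subset V$ be a lattice with basis $x_1,\dots,x_{n-1}$. There is a polynomial $\Den^\circ(X,L)$ such that
\[
\Den^\circ(f^{-s},L)=\frac{\Den(H^{r-1+s}\perp\langle-\epsilon\rangle,L)}{\prod_{i=s+1}^{s+r-1}(1-f^{-2i})}\qquad(s\ge0),
\]
and
\[
\chi\bigl(\cN^\circ,\ \cO_{\cZ^\circ(x_1)}\otimes^{\mathbb L}\cdots\otimes^{\mathbb L}\cO_{\cZ^\circ(x_{n-1})}\bigr)=-\frac{\mathrm d}{\mathrm dX}\Den^\circ(X,L)\Big|_{X=1}.
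\]
\end{Cor}

\begin{proof}
At a $k$-point of $\cZ(x_0)$ we have $x_0\notin\pi P$, since $q(x_0)$ is a unit. So $x_0(\omega)\neq0$, in the notation of Proposition \ref{divisor}, and the equation of $\cZ(x_0)$ is nonzero on the tangent space of $\cN_k$. This proves the formal smoothness. The Cartier property follows from Proposition \ref{divisor}(1). The Euler characteristic above is then $\Int(L\perp\langle\epsilon\rangle)$.

Let $v\in H^{r+s}$ with $q(v)\equiv\epsilon$ modulo $\varpi^j$, where $j\ge d$. Then $\delta h(\cdot,v)$ maps $H^{r+s}$ onto $B$. By the proof of Lemma \ref{split}, $v$ lies in an orthogonal summand $H$, and so $v^\perp\cong H^{r-1+s}\perp\langle-\epsilon\rangle$. Counting first the images of $x_0$ modulo $\varpi^j$, we obtain
\[
\Den(H^{r+s},L\perp\langle\epsilon\rangle)=\Den(H^{r+s},\langle\epsilon\rangle)\,\Den(H^{r-1+s}\perp\langle-\epsilon\rangle,L).
\]
By Proposition \ref{den}, it follows that $\Den^\circ(X,L)=\Den(X,L\perp\langle\epsilon\rangle)$. Now apply Theorem \ref{final}.
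\end{proof}

\appendix

\section{The proof of Lemma \ref{cancel}}\label{appA}

A summand $H^a$ of $M$ splits off from every integral member of $\cS(M,x)$. By Lemma \ref{split} we may therefore assume that $M$ has rank $t=t(M)$, so that $M\subset\pi M^\vee$. Recall that $t\geq3$ is odd. Put $c=q(x)$.

The lattice $M+B(x+y)$ is integral exactly when $y\in M^\vee$ and $q(y)+c\in A$. Its type is then $t+1$ if $y\in\pi M^\vee$, and $t-1$ otherwise. Since $\mu(t+1)=(1-f^{t-1})\mu(t-1)$, we must show that
\[
\mathrm{vol}\{y\in M^\vee:q(y)+c\in A\}=f^{t-1}\,\mathrm{vol}\{y\in\pi M^\vee:q(y)+c\in A\}.
\]
Put $G(a)=\int_{M^\vee}\psi(aq(y))\,dy$, and give $A$ volume one. The left side is $\int_AG(a)\psi(ac)\,da$. After the substitution $y\mapsto\pi y$, the right side is $f^{-1}\int_AG(\varpi a)\psi(ac)\,da$. So we must show that
\begin{equation}\label{gauss}
\int_AG(a)\psi(ac)\,da=\int_{\varpi A}G(a)\psi(ac/\varpi)\,da.
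\end{equation}
Since $\ord c\ge1-d$, both characters are trivial on $\varpi^dA$. So this ideal contributes equally to the two sides. We claim that
\begin{equation}\label{signchange}
G(\epsilon a)=\eta(\epsilon)G(a)\qquad\text{for }\epsilon\in A^\times\text{ and }0\le\ord a<d.
\end{equation}
Granting this, choose a unit $\epsilon\equiv1$ modulo $\varpi^{d-1}$ with $\eta(\epsilon)=-1$. The substitution $a\mapsto\epsilon a$ leaves each character in \eqref{gauss} unchanged on its domain of integration. So the region $\ord a<d$ contributes zero to both sides, and \eqref{gauss} follows.

It remains to prove \eqref{signchange}. By \cite[Section 4]{Ja}, $M^\vee$ is an orthogonal sum of modular lattices $J$ of rank $1$ or $2$, and $G$ is the product of the corresponding integrals $G_J$. The number of summands of rank $1$ is odd. So it suffices to show that $G_J(\epsilon a)=\eta(\epsilon)^{\operatorname{rank}J}G_J(a)$.

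Put $J_0=J\cap a^{-1}J^\vee$. Since $J$ is modular, $J_0$ is either $J$ or $a^{-1}J^\vee$. The function $\psi(aq(\cdot))$ is a character of $J_0$, and translation by $J_0$ shows that $G_J(a)=0$ unless this character is trivial. As $\Nm(B)$ generates $A$ as a topological group, the character is trivial exactly when $aq(J_0)\subset A$. This condition depends only on $\ord a$. So we may assume that it holds.

If $J_0=a^{-1}J^\vee$, then $J_0$ is integral for the form $aq$ and has dual $J$. By \cite[Chapter II]{We}, $G_J(a)$ is then the Weil index of $aq$ on $J\otimes_BE$, times a positive number which depends only on $\ord a$. The Weil index is multiplicative in orthogonal sums, and that of $a\Nm$ is $\eta(a)$ times that of $\Nm$. Diagonalizing $J\otimes_BE$ gives the assertion.

If $J_0=J$, then $G_J(a)=G_J(\epsilon a)=\mathrm{vol}(J)$, which is the assertion in rank $2$. This case does not occur in rank $1$. Indeed, $J$ is then the dual of an integral lattice of rank $1$, so a generator $y$ of $J$ has $\ord q(y)\le-d$, and $aq(y)\notin A$. \qed

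\section{Examples}\label{appB}

\subsection{Rank two}
Let $\epsilon\in A^\times$ with $\eta(\epsilon)=-1$, and let $L=\langle1\rangle\perp\langle-\epsilon\rangle$. We have $\ell(L^\vee/L)=2d$ and $\ell(\cO_\bD^\vee/\cO_\bD)=2$. Since $L$ represents a unit, $\cO_\bD/L\cong B/\pi^{d-1}$. Hence
\[
\Int(L)=\dDen(L)=2d.
\]
This is $2$ for odd $p$. It is $4$ in Case 1 and $6$ in Case 2 of \cite{C2,C3}.

\subsection{Rank four}
Let $E=\mathbb Q_2(i)$ and $\pi=1+i$, and let $L$ have Gram matrix $\mathrm{diag}(1,1,1,-1)$. Its span is nonsplit, and $L^\vee=\frac12L$. The vector $v/\pi$, for $v\in L$, has integral norm exactly when $v$ has even weight in $L/\pi L=\mathbb F_2^4$. There are $48$ primitive classes $v\in L/2L$ for which $v/2$ has integral norm. The integral lattices $L'\supset L$ are counted as follows.
\[
\begin{array}{c|cccccc}
L'/L&0&B/\pi&(B/\pi)^2&(B/\pi)^3&B/\pi^2&B/\pi^2\oplus B/\pi\\ \hline
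t(L')=4&1&7&3&0&0&0\\
t(L')=2&0&0&4&1&24&12
\end{array}
\]
Therefore
\[
\Den(X,L)=(1-X^2)\bigl((1-4X^2)(1+7X^2+3X^4)+28X^4+13X^6\bigr)=(1-X^2)(1+X^2)^3.
\]
By Theorem \ref{final}, the four special divisors have intersection number $16$.

\end{document}
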